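\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\lnew}{\lambda_{\mathrm{new}}}
\newcommand{\carea}{c_{\mathrm{area}}}

\title[The exponent $1/2$ in large genus]{Simply connected limits and the exponent $1/2$ for translation surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kontsevich and Zorich conjectured that the second Lyapunov exponent of a non-hyperelliptic component of a stratum of translation surfaces tends to $1/2$ with the genus. We show that $1/2$ is the exact exponent of the universal cover of a translation surface, and we pass the upper bound to surfaces of large finite genus. All new exponents of a random cover of large degree are at most $1/2+o(1)$. In particular, $\lambda_2\le 1/2+o(1)$ for a random square-tiled surface. In every non-hyperelliptic component in genus $g$, all but $o(g)$ exponents are at most $1/2+o(1)$. The full conjecture remains open.
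\end{abstract}
\maketitle

\section{Introduction}
A {\em closed translation surface} is built from finitely many polygons by gluing pairs of sides by translations. Its straight-line flows are governed by the {\em Lyapunov exponents} $1=\lambda_1\geq\lambda_2\geq\dots\geq\lambda_g\geq0$, where $g$ is the genus. A typical trajectory of length $T$ strays from its asymptotic direction in homology by about $T^{\lambda_2}$ \cite{Forni,Zorich}. The same exponents give the diffusion rates of periodic infinite surfaces \cite{DHL}.

Hooper \cite{Hooper} introduced a topology in which surfaces of finite genus can converge to infinite ones. He suggested that such limits may be simpler than surfaces of high genus, and that information should be carried from a limit back to its approximations. The aim of this article is to do this for Lyapunov exponents.

The guiding problem is a conjecture of Kontsevich and Zorich \cite{K,Zorich}: along non-hyperelliptic components of strata, $\lambda_2\to1/2$ as $g\to\infty$. In other words, a straight line on a surface of large genus should fluctuate like a random walk. We recall what is known:
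\begin{itemize}
\item Forni proved that $\lambda_2<1$ \cite{Forni}. His gap is not uniform in the genus.
\item In the hyperelliptic components, $\lambda_2\to1$ \cite{EKMZ}.
\item In the other components, the average of $\lambda_1,\dots,\lambda_g$ is asymptotically between $1/6$ and $1/4$. This follows from the sum formula of \cite{EKZ} and the asymptotics of Siegel--Veech constants \cite{AggSV,CMSZ}.
\end{itemize}
None of these results singles out the number $1/2$.

We find this number on the universal cover, and transfer it to closed surfaces in two settings. For random covers, including random square-tiled surfaces, it bounds every new exponent. For non-hyperelliptic components of strata, it bounds all but a vanishing proportion of the exponents. This falls short of the conjecture in two ways. For strata we do not exclude $o(g)$ exceptional exponents, and in neither setting do we prove the matching lower bound.

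Several ideas come from elsewhere. Our theorem on covers is modeled on Friedman's theorem for graphs \cite{Friedman}. Like the work of Hide and Magee on hyperbolic surfaces \cite{HM}, it rests on strong convergence of random permutations \cite{BC,MPvH}. Our estimate on the universal cover is in the spirit of Haagerup's inequality \cite{Haagerup}. The bound $1/2$ is already familiar for cocycles twisted by a typical {\em abelian} character \cite{BS}. Bowen, Rafi and Vallejos \cite{BRV} announced that random surfaces in the principal stratum have a simply connected local limit. We need a weaker statement in all strata, which we prove by distortion estimates in the style of Kerckhoff \cite{Kerckhoff}.

In \S\ref{sect:definitions} we fix definitions, and in \S\ref{sect:results} we state the results. In \S\ref{sect:approach} we state the ingredients of the proofs, and \S\ref{sect:outline} says where each is established.

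\section{Exponents and covers}\label{sect:definitions}

\subsection{Lyapunov exponents}
Each closed translation surface $X$ comes with a finite non-empty set $\Sigma$ of {\em singularities}, which contains all cone points. We write $|\cdot|$ for area. The Teichm\"uller flow is the action of $g_t=\mathrm{diag}(e^t,e^{-t})$ on a stratum.

The {\em Kontsevich--Zorich cocycle} is the identity map of $H^1(X;\R)$, measured from the Hodge norm of $X$ to that of $g_tX$. It distorts norms by at most $e^{|t|}$ \cite{Forni}. So if $\mu$ is a $g_t$-invariant probability measure, the cocycle has Lyapunov exponents $\pm\lambda_1,\dots,\pm\lambda_g$ at $\mu$-almost every $X$. The exponents of a component of a stratum are those of its Masur--Veech measure. The exponents of a lattice surface are those of the Haar measure on its $\SL(2,\R)$ orbit.

By Poincar\'e recurrence, $\mu$-almost every $X$ has no horizontal or vertical saddle connection. Its horizontal and vertical flows are then minimal. We make this assumption on $X$ throughout the proofs.

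\subsection{Random covers}
We treat two models together:
\begin{itemize}
\item In the {\em branched model}, $\Gamma=\pi_1(X\smallsetminus\Sigma)$ and $\tilde X$ is the universal cover of $X\smallsetminus\Sigma$. This is a planar surface in the sense of \cite{Hooper}.
\item In the {\em unbranched model}, $X$ has genus at least two, $\Sigma$ is the set of cone points, $\Gamma=\pi_1(X)$, and $\tilde X$ is the universal cover of $X$.
\end{itemize}
A homomorphism $\rho:\Gamma\to S_N$ determines a degree $N$ cover $p:X_\rho\to X$ by a closed, possibly disconnected, translation surface. A {\em random cover} is given by a uniformly random $\rho$. The {\em new cohomology} is $H^1(X_\rho;\R)/p^*H^1(X;\R)$. We write $\lnew(X,\rho)$ for the top exponent of the cocycle on this space, and set $\lnew=0$ if the space is trivial. If $X_\rho$ is disconnected, then $\lnew=1$.

\section{Main Results}\label{sect:results}

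\begin{theorem}[Random covers]\label{thm:covers}
Let $\mu$ be a $g_t$-invariant probability measure on a stratum of unit area surfaces. Choose $X$ according to $\mu$, and choose a random cover of degree $N$ in either model. For every $\epsilon>0$,
$$\lim_{N\to\infty}\Prob\big(\lnew(X,\rho)>\tfrac12+\epsilon\big)=0.$$
\end{theorem}

A pair of permutations in $S_N$ describes the horizontal and vertical gluings of a surface tiled by $N$ squares. For these surfaces we obtain the upper half of the Kontsevich--Zorich prediction.

\begin{corollary}[Square-tiled surfaces]\label{cor:origami}
For every $\epsilon>0$, the proportion of pairs in $S_N\times S_N$ whose square-tiled surface is connected and has $\lambda_2\le\frac12+\epsilon$ tends to one as $N\to\infty$.
\end{corollary}

The theorem also applies to a single periodic orbit of $g_t$.

\begin{corollary}[Pseudo-Anosov maps]\label{cor:pA}
Let $\phi$ be an affine automorphism of $(X,\Sigma)$ with derivative $\mathrm{diag}(\Lambda,\Lambda^{-1})$, where $\Lambda>1$, and let $\epsilon>0$. With probability tending to one as $N\to\infty$, every lift to $X_\rho$ of a power $\phi^m$, $m\geq1$, has spectral radius at most $\Lambda^{m(1/2+\epsilon)}$ on the new cohomology.
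\end{corollary}

In the next statement, the lower bound is inherited from genus two.

\begin{corollary}\label{cor:principal}
There are lattice surfaces $X_g$ in the principal stratum of genus $g$ so that $\lambda_2(X_g)\to\frac12$ as $g\to\infty$.
\end{corollary}

Our second theorem concerns the strata themselves. It places no restriction on the number or the orders of the zeros.

\begin{theorem}[Strata]\label{thm:strata}
For every $\epsilon>0$ there is a $g_0$ with the following property. If $\sC$ is a non-hyperelliptic component of a stratum of Abelian differentials of genus $g\geq g_0$, then
$$\#\{i~:~\lambda_i(\sC)>\tfrac12+\epsilon\}\le\epsilon g.$$
\end{theorem}

\section{General Approach}\label{sect:approach}
We replace the cocycle by an averaging operator, which makes sense on infinite covers as well as on finite ones.

A {\em transversal} $J$ is a non-empty finite union of disjoint closed horizontal segments in $X\smallsetminus\Sigma$. Cut $J$ at each point whose upward trajectory hits $\Sigma$ or an endpoint of $J$ no later than its first return. Flowing the pieces upward until they return decomposes $X$ into finitely many open rectangles, the {\em $J$-rectangles}. We write $w(R)$ and $h(R)$ for the width and height of a rectangle $R$.

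The $J$-rectangles lift to $X_\rho$ and to $\tilde X$. On each of these surfaces, $E_J$ denotes the orthogonal projection of $L^2$ onto the functions which are constant on each (lifted) $J$-rectangle. It preserves the space $L^2_0(X_\rho)$ of functions whose sum over each fiber of $p$ is zero.

Our transversals are random. Choose $X$ according to a $g_t$-invariant probability measure, and choose $K$ independent points of $X$ uniformly with respect to area. Let $J_t$ be the union of the horizontal segments of length $e^{-t}$ which have these points as left endpoints. Almost surely, $J_t$ is a transversal for all $t\geq0$. We define
$$P_t=E_{J_t}E_{J_0}.$$

\begin{proposition}[Averaging]\label{prop:averaging}
Let $\theta\geq0$ and $t>0$.
\begin{enumerate}
\item The quantity $\Ex\sum_i(\lambda_i-\theta)^+$ is at most the expected number of singular values of $P_t$ on $L^2(X)$ which exceed $e^{(\theta-1)t}$.
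\item For a random cover,
$\Ex(\lnew-\theta)^+\le\Prob\big(\|P_t\|_{L^2_0(X_\rho)}>e^{(\theta-1)t}\big)$.
\end{enumerate}
\end{proposition}

Since $t$ is fixed in this proposition, we may let the genus tend to infinity first. The following result describes the limit, and is the source of the number $1/2$.

\begin{theorem}[Square root cancellation]\label{thm:planar}
Let $\mu$ be as in Theorem \ref{thm:covers}, and let $K=1$. In either model,
$$\frac1t\log\|P_t\|_{L^2(\tilde X)}\to-\frac12\quad\text{in probability as $t\to\infty$.}$$
\end{theorem}

To return to finite covers we use the following theorem. It is due to Bordenave and Collins \cite{BC} for free groups, and to Magee, Puder and van Handel \cite{MPvH} for surface groups. We state it in its standard form with matrix coefficients.

\begin{theorem}[Strong convergence]\label{thm:strong}
Let $\Gamma$ be a finitely generated free group, or the fundamental group of a closed orientable surface of genus at least two. Let $M$ be a finite matrix over the group algebra of $\Gamma$, and let $\rho:\Gamma\to S_N$ be uniformly random. As $N\to\infty$, the norm of $M$ in the representation $\rho$ on vectors of sum zero converges in probability to the norm of $M$ in the regular representation.
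\end{theorem}

For strata we use local information instead. Let $\sC$ be a component of a stratum of genus $g$ with $s$ zeros. Each surface in $\sC$ has $n=2g-2+s$ separatrices, or {\em prongs}, in each direction. Note that $2g-1\le n\le 4g-4$. Let $\nu$ be the probability measure on $\sC$ whose density in period coordinates is proportional to $e^{-|X|}$. It is $\SL(2,\R)$-invariant and projects to the Masur--Veech measure. The area $|X|$ has the Gamma distribution with parameter $n+1$, so $|X|/n\to1$ in probability as $g\to\infty$.

\begin{proposition}[Prongs]\label{prop:prongs}
Let $\sC$ be non-hyperelliptic. Choose $X$ according to $\nu$, and choose one of its $n$ prongs in a fixed direction uniformly. Let $I$ be the open initial segment of length $L$ of this prong.
\begin{enumerate}
\item The probability that a perpendicular segment of length less than $\delta$ joins $I$ to $\Sigma$ is at most $8\delta L$.
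\item For fixed $L$, the probability that a perpendicular segment of positive length at most $L$ joins $I$ to itself tends to zero as $g\to\infty$, uniformly in $\sC$.
\end{enumerate}
\end{proposition}

\section{Outline of remainder of paper}\label{sect:outline}
In \S\ref{sect:averaging}, we compare $P_t$ with the cocycle and prove Proposition \ref{prop:averaging}.

In \S\ref{sect:planar}, we work on the universal cover and prove Theorem \ref{thm:planar}.

In \S\ref{sect:covers}, we deduce Theorem \ref{thm:covers} and its corollaries.

In \S\ref{sect:prongs}, we prove Proposition \ref{prop:prongs}. We use it in \S\ref{sect:strata} to prove Theorem \ref{thm:strata}.

\section{Cohomology and averaging}\label{sect:averaging}
All cohomology has real coefficients. Let $J$ be a transversal. A vertical segment crossing a $J$-rectangle $R$ defines a class $\gamma_R\in H_1(X,J)$. These classes generate, because wherever a path crosses the vertical side of a rectangle it can be slid along that side onto $J$. For $v\in H^1(X,J)$, let $f^J_v$ be the function equal to $v(\gamma_R)/h(R)$ on each $R$. Then $v\mapsto\|f^J_v\|_{L^2}$ is a Euclidean norm, which we call the {\em rectangle norm}.

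\begin{lemma}\label{lem:expectation}
Identify $H^1(X,J_0)$ with $H^1(X,J_t)$ by inclusion. Then $f_v^{J_t}=P_tf_v^{J_0}$.
\end{lemma}
\begin{proof}
Let $R'$ be a $J_t$-rectangle. Almost every vertical segment crossing $R'$ is a concatenation of segments crossing $J_0$-rectangles. The integral of $f^{J_0}_v$ along it is therefore $v(\gamma_{R'})$. So the average of $f_v^{J_0}$ over $R'$ is $v(\gamma_{R'})/h(R')$.
\end{proof}

The same definitions and the same lemma apply to $X_\rho$ with the transversals $p^{-1}(J_t)$.

\begin{proof}[Proof of Proposition \ref{prop:averaging}]
Let $\Omega$ be the probability space whose points $\omega$ consist of $X$, the $K$ chosen points and, in case (2), the homomorphism $\rho$. The map $g_t$ preserves the measure on $\Omega$. It carries $J_t(\omega)$ to $J_0(g_t\omega)$, preserves areas, and divides heights by $e^t$. By Lemma \ref{lem:expectation}, the time $t$ cocycle on $H^1(X,J_0)$, measured in rectangle norms, is a restriction of $e^tP_t$.

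In case (1), let $H=H^1(X)$, and give it the quotient norm from $H^1(X,J_0)$. In case (2), let $H$ be the new cohomology. The transfer map
$$p_*:H^1\big(X_\rho,p^{-1}(J_0)\big)\to H^1(X,J_0)$$
sums $f_v^{J_0}$ over fibers. Its kernel is complementary to the pulled back classes, and so maps onto $H$. The kernel is invariant under the cocycle and is represented by functions in $L^2_0(X_\rho)$. Give $H$ the quotient norm from this kernel.

Let $s_1(\omega)\geq s_2(\omega)\geq\cdots$ be the singular values of the time $t$ cocycle on $H$ in these norms. Passing to subspaces and quotients does not increase singular values. So $s_j$ is at most the $j$-th singular value of $e^tP_t$, on $L^2(X)$ or $L^2_0(X_\rho)$ respectively. In particular, $s_j\le e^t$.

Fix $k$, and let $F(\omega)=\#\{j\le k:s_j(\omega)>e^{\theta t}\}$. For all $i\le k$ we have
$$\log(s_1\cdots s_i)\le t\,(i\theta+F).$$
The left side is the logarithm of the norm on the $i$-th exterior power, so it is subadditive along orbits. By Poincar\'e recurrence, almost every orbit returns infinitely often to a set on which our norm and the Hodge norm are boundedly equivalent. Computing exponents along these returns gives
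$$\sum_{j\le i}(\lambda_j-\theta)\le\bar F\qquad\text{for all $i\le k$},$$
where the $\lambda_j$ are the exponents on $H$ and $\bar F$ is the Birkhoff average of $F$. Maximizing over $i$ and integrating yields $\Ex\sum_{j\le k}(\lambda_j-\theta)^+\le\Ex F$. Take $k=g$ for (1) and $k=1$ for (2).
\end{proof}

\section{The universal cover}\label{sect:planar}

\subsection{Apexes}
In both models, $\tilde X$ is a topological plane with a flat metric whose cone angles, if any, exceed $2\pi$. Segments in this section avoid the singularities. The Gauss--Bonnet formula gives the following fact:
\begin{itemize}
\item[($*$)] A simple closed curve in $\tilde X$ made of horizontal and vertical segments has at least four corners. If it has exactly four, it bounds a Euclidean rectangle containing no singularity.
\end{itemize}
In particular, a horizontal segment and a vertical segment meet at most once.

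Fix a basepoint $o\in\tilde X$. Call a horizontal leaf {\em regular} if it is bi-infinite and avoids $o$. A regular leaf meets each vertical segment at most once, so it is properly embedded. It therefore cuts $\tilde X$ into an upper side and a lower side.

Let $\sigma$ be a compact vertical segment. All but countably many points of $\sigma$ lie on regular leaves, and the upper sides of these leaves decrease as we move up $\sigma$. So there is a unique point of $\sigma$, its {\em apex}, with the following property. Regular leaves crossing $\sigma$ below the apex have $o$ on their upper side, and those crossing above the apex have $o$ on their lower side.

\begin{lemma}\label{lem:apex}
Let $x\neq x'$ be the endpoints of a horizontal segment, lying on vertical segments $\sigma$ and $\sigma'$. Suppose that both points are at distance more than $m$ below the respective apexes, or that both are at distance more than $m$ above them. Then $[x,x']$ is a side of a rectangle of height $m$ containing no singularity.
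\end{lemma}
\begin{proof}
We treat the first case, the second being symmetric. Choose $y>m$ so that the points $q\in\sigma$ and $q'\in\sigma'$ at height $y$ above $x$ and $x'$ are below the apexes and lie on regular leaves $\ell$ and $\ell'$. Let $U$ be the path which runs down from $q$ to $x$, across to $x'$, and up to $q'$. It is embedded by ($*$).

Suppose that $\ell$ meets $U$ only at $q$, and that $\ell'$ meets $U$ only at $q'$. Then the two leaves are distinct, and each lies on the lower side of the other. So their upper sides are disjoint. This is impossible, since both contain $o$.

We may thus assume that $\ell$ meets $U$ again. Follow $\ell$ from $q$ to a first such point, and return to $q$ along $U$. This is a simple closed curve with at most four corners. By ($*$), it bounds a rectangle without singularities, whose base is $[x,x']$ and whose height is $y$.
\end{proof}

\subsection{The norm estimate}
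The lemma says that few trajectories through a given horizontal segment are far from their apexes. On the other hand, little of a given trajectory is close to its apex. We now balance these two facts at each scale.

\begin{lemma}\label{lem:norm}
Let $J'\subset J$ be transversals, each a single segment, with $J$ of length one. Let $w_-$ be the least width and $h_+$ the greatest height of a $J$-rectangle. Let $h'_-$ and $h'_+$ be the least and greatest heights of a $J'$-rectangle. Suppose that $A\geq1$ bounds the area of every rectangle in $\tilde X$ without singularities which has width at most $1$ and height at most $h'_+$. Then
$$\|E_{J'}E_J\|_{L^2(\tilde X)}\le(2+\log_2^+h'_+)\left(\frac{4A(2+h_+)}{w_-\,h'_-}\right)^{1/2}.$$
\end{lemma}
\begin{proof}
Let $\tilde J'\subset\tilde J$ be the preimages in $\tilde X$. Let $f,f'\in L^2(\tilde X)$ be non-negative and constant on the lifted $J$-rectangles and $J'$-rectangles, respectively. It suffices to bound $\langle f,f'\rangle$.

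For $x\in\tilde J$, let $h(x)$ be the return time to $\tilde J$, and let $f(x)$ and $f'(x)$ be the values just above $x$. Both functions are constant along the trajectory of $x$ until its return, so
$$\langle f,f'\rangle=\int_{\tilde J}ff'h\,dx.$$
Almost every $x\in\tilde J$ lies on a unique vertical segment $\sigma(x)$ which crosses a lifted $J'$-rectangle and does not end at $x$. Let $m(x)$ be the distance from $x$ to the apex of $\sigma(x)$. Set
$$Q_0=\{m\le1\}\qquad\text{and}\qquad Q_k=\{2^{k-1}<m\le2^k\}\quad\text{for $k\geq1$}.$$
At most $2+\log_2^+h'_+$ of these sets are non-empty.

Fix a component of $\tilde J$, and let $k\geq1$. By Lemma \ref{lem:apex}, the points of $Q_k$ in this component which lie below their apexes form a set of diameter at most $A/2^{k-1}$. The same holds for those above their apexes. So $Q_k$ meets the component in measure at most $4A2^{-k}$. This is also true for $k=0$. The base of each lifted $J$-rectangle lies in one component, and so
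\begin{equation}\label{eq:horizontal}
\int_{Q_k}f^2h\,dx\le\frac{4A2^{-k}}{w_-}\,\|f\|^2.
\end{equation}

Now fix a vertical segment $\sigma$ crossing a lifted $J'$-rectangle. The points $x\in Q_k$ with $\sigma(x)=\sigma$ lie within $2^k$ of its apex. The arcs of length $h(x)$ above them have disjoint interiors, so their total length is at most $2^{k+1}+h_+$. Since $f'$ is constant on $\sigma$, which has length at least $h'_-$, integrating over all such $\sigma$ gives
\begin{equation}\label{eq:vertical}
\int_{Q_k}f'^2h\,dx\le\frac{2^{k+1}+h_+}{h'_-}\,\|f'\|^2.
\end{equation}
The product of the coefficients in \eqref{eq:horizontal} and \eqref{eq:vertical} is at most $4A(2+h_+)/(w_-h'_-)$. Apply the Cauchy--Schwarz inequality on each $Q_k$, and sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
We apply Lemma \ref{lem:norm} with $J=J_0$ and $J'=J_t$. Let $w'_-$ be the least width of a $J_t$-rectangle. By invariance of the measure, the distributions of $e^{-t}h'_-$, $e^{-t}h'_+$ and $e^tw'_-$ do not depend on $t$.

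For the upper bound, it remains to show that we can take $A=e^{o(t)}$ in probability. Let $D(X)$ be the supremum of the side lengths of open squares, with horizontal and vertical sides, which immerse by local translations into $X\smallsetminus\Sigma$. It is at most twice the diameter of $X$. The function $s\mapsto\log D(g_sX)$ is $1$-Lipschitz. By the ergodic theorem applied to its increments, $\frac1s\log D(g_sX)$ converges almost surely, and by recurrence the limit is zero.

Consider a rectangle without singularities of width $a\le1$ and height $b\le h'_+$, with $ab\geq1$. It becomes a square under $g_s$ for $s=\frac12\log(b/a)$, and $0\le s\le\log h'_+$. So $ab\le D(g_sX)^2$. This gives $A=e^{o(t)}$, and hence $\|P_t\|\le e^{-t/2+o(t)}$ in probability.

For the lower bound, let $R$ be a lifted $J_0$-rectangle. The lifted $J_t$-rectangles cut $R$ into vertical strips, and all but the two outer strips have width at least $w'_-$. So $R$ meets at most $2+1/w'_-$ of them, each of area at most one. The function $P_t\mathbf 1_R$ is supported on their union and has integral $|R|$. By the Cauchy--Schwarz inequality,
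$$\|P_t\|^2\geq\frac{\|P_t\mathbf 1_R\|^2}{|R|}\geq\frac{|R|}{2+1/w'_-}.$$
The right side is $e^{-t+o(t)}$ in probability.
\end{proof}

\section{Random covers}\label{sect:covers}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Take $K=1$, and fix $X$, the chosen point and $t$. Choose lifts $\tilde R_i$ of the $J_0$-rectangles and $\tilde R'_j$ of the $J_t$-rectangles to $\tilde X$. Define a matrix over the group algebra of $\Gamma$ by
$$M_{ji}=\sum_{\gamma\in\Gamma}\frac{|\tilde R'_j\cap\gamma\tilde R_i|}{|\tilde R'_j|^{1/2}|\tilde R_i|^{1/2}}\,\gamma.$$
The sum is finite, because two rectangles in $X$ meet in finitely many components.

Away from the singularities, $X_\rho$ is the quotient of $\tilde X\times\{1,\dots,N\}$ by $\Gamma$. Use the normalized indicator functions of lifted rectangles as orthonormal bases. Then $P_t$ on $L^2(\tilde X)$ is given by $M$ in the regular representation, and $P_t$ on $L^2_0(X_\rho)$ is given by $M$ in the representation $\rho$ on vectors of sum zero. By Theorem \ref{thm:strong},
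$$\|P_t\|_{L^2_0(X_\rho)}\to\|P_t\|_{L^2(\tilde X)}\quad\text{in probability as $N\to\infty$.}$$

Now let $X$ and the point be random, and let $\theta=\frac12+\frac\epsilon2$. By Proposition \ref{prop:averaging} and dominated convergence,
$$\limsup_{N\to\infty}\Ex(\lnew-\theta)^+\le\Prob\big(\|P_t\|_{L^2(\tilde X)}\geq e^{(\theta-1)t}\big).$$
By Theorem \ref{thm:planar}, the right side tends to zero as $t\to\infty$. So the left side is zero, and Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:origami}]
Let $\mu$ be the Haar measure on tori with one marked point, and use the branched model. The covers of degree $N$ form finitely many $\SL(2,\R)$ orbits, and $g_t$ is ergodic on each. The probability of an orbit is the proportion of pairs in $S_N\times S_N$ whose surface belongs to it. For a connected cover, $\lambda_2=\lnew$, where we set $\lambda_2=0$ in genus one. For a disconnected cover, $\lnew=1$. Apply Theorem \ref{thm:covers}.
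\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pA}]
The $g_t$ orbit of $X$ is periodic. Let $\mu$ be its invariant probability measure. If $\phi^m$ lifts to $X_\rho$, then the spectral radius of the lift on the new cohomology is $\Lambda^{m\lnew(X,\rho)}$. Apply Theorem \ref{thm:covers}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:principal}]
Let $\mu$ be the Haar measure on the orbit of a lattice surface in $\sH(1,1)$. It has $\lambda_2=\frac12$ by \cite{Bainbridge}. A connected unbranched cover of degree $g-1$ is a lattice surface in the principal stratum of genus $g$, and its second exponent is $\max\{\frac12,\lnew\}$. Apply Theorem \ref{thm:covers} in the unbranched model.
\end{proof}

\section{Prongs in large genus}\label{sect:prongs}

\subsection{Two known results}
We first recall the Siegel--Veech formula \cite{VeechSiegel,EKZ}. There is a constant $\carea(\sC)$ so that for all $r>0$,
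\begin{equation}\label{eq:SV}
\int\sum_C|C|\,d\nu=\pi r^2\carea(\sC),
\end{equation}
where $C$ ranges over the maximal cylinders of $X$ with circumference at most $r$. (The formula is usually stated for unit area, and is unchanged by scaling.)

The constants $\carea(\sC)$ are bounded over all non-hyperelliptic components. Indeed, by \cite{CMSZ}, their volume-weighted average over the components of a stratum tends to $\frac12$, and the two spin parities have asymptotically equal volume. Both statements are uniform as $g\to\infty$. The hyperelliptic components have a vanishing share of the volume, by \cite{AEZ} and \cite{AggVol}. This is our only use of the hypothesis that $\sC$ is non-hyperelliptic.

Second, we recall Veech's zippered rectangles \cite{Veech,Yoccoz}. Let $d=n+1$. A {\em datum} consists of an irreducible permutation $\pi$ of $\{1,\dots,d\}$, widths $w\in\R_{>0}^d$, and a vector $\tau\in\R^d$ so that the numbers
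$$a_j=\sum_{i\le j}\tau_i\qquad\text{and}\qquad b_j=-\sum_{\pi(i)\le j}\tau_i$$
are positive for $1\le j\le n$. A datum determines a surface with a marked rightward prong, together with an initial segment $\hat I$ of this prong of length $\|w\|=\sum w_i$. The return map to $\hat I$ is the interval exchange $(\pi,w)$. Its rectangles have heights
$$h_i=a_{i-1}+b_{\pi(i)-1},\qquad\text{where $a_0=b_0=0$}.$$
The $n$ downward prongs first reach the interior of $\hat I$ at distances $a_1,\dots,a_n$, and the upward prongs do so at distances $b_1,\dots,b_n$.

For $L>0$, let $\sF_L$ be the set of data which determine a surface in $\sC$ and satisfy
$$\|w\|-\min\{w_d,w_{\pi^{-1}(d)}\}<L\le\|w\|.$$
This is a fundamental domain for Rauzy--Veech induction. Up to sets of measure zero, it parameterizes the surfaces in $\sC$ with a marked rightward prong. Our probability measure on these has density $Z^{-1}e^{-\sum w_ih_i}$ with respect to $dw\,d\tau$, where $Z$ does not depend on $L$. Since $\pi(d)\neq d$, we have $\|w\|<2L$ on $\sF_L$.

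\subsection{Raising and widening}
Call a datum {\em $\delta$-thick} if $a_j\geq\delta$ and $b_j\geq\delta$ for $1\le j\le n$. In this case, no vertical segment of length less than $\delta$ joins the interior of $\hat I$ to $\Sigma$. Also, all heights $h_i$ are at least $\delta$.

\begin{lemma}\label{lem:raise}
The $\delta$-thick data have probability at least $e^{-8\delta L}$ in $\sF_L$.
\end{lemma}
\begin{proof}
Fix $\pi$. Form a directed graph on $\{1,\dots,d\}$ from the two paths
$$1\to2\to\dots\to d\qquad\text{and}\qquad\pi^{-1}(1)\to\pi^{-1}(2)\to\dots\to\pi^{-1}(d).$$
A set of vertices with no outgoing edge is a final segment of both paths. Since $\pi$ is irreducible, the graph is strongly connected. Close up each of the two paths by a simple directed path, and add the two resulting closed wal$\,$ks. This gives a circulation with flow at least $1$ along each edge and at most $4$ into each vertex.

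Let $a^0_j$ and $b^0_j$ be the flows along the $j$-th edges of the two paths, and set them to zero for $j=0$ and $j=d$. By conservation of flow at $i$, we can define
$$\tau^0_i=a^0_i-a^0_{i-1}=b^0_{\pi(i)-1}-b^0_{\pi(i)}.$$
The translation $\tau\mapsto\tau+\delta\tau^0$ raises each $a_j$ and $b_j$ with $1\le j\le n$ by at least $\delta$, and raises each $h_i$ by at most $4\delta$. So it maps $\sF_L$ injectively into the $\delta$-thick part of $\sF_L$, and multiplies the density by at least $e^{-4\delta\|w\|}\geq e^{-8\delta L}$.
\end{proof}

\begin{lemma}\label{lem:widen}
The set $\mathcal B\subset\sF_L$ of $\delta$-thick data with $h_i\le L$ for some $i$ has probability at most
$$\frac{9\pi Le^{4L^2}}{2\delta}\cdot\frac{\carea(\sC)}{n}.$$
\end{lemma}
\begin{proof}
Given a datum in $\mathcal B$, add $4L$ to $w_i$ for the first index $i$ with $h_i\le L$. The result is a $\delta$-thick datum in $\sF_{5L}$. This map is injective, because $w_i$ becomes the only width exceeding $2L$. It preserves $dw\,d\tau$ and multiplies the density by at least $e^{-4L^2}$. So its image $\mathcal B'$ satisfies $\Prob(\mathcal B)\le e^{4L^2}\Prob(\mathcal B')$.

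In the new datum, the interval exchange moves the $i$-th interval by at most the sum of the other widths, which is less than $2L$. So the top and bottom of the $i$-th rectangle are glued to each other along a segment of length more than $2L$. The parallelogram which joins the two copies of this segment is filled by closed geodesics of length at most $3L$. Let $V$ be the part of the parallelogram at height less than $\delta$ above its base. Then $|V|\geq2L\delta$, and $V$ lies in a cylinder of circumference at most $3L$.

We claim that on a fixed surface, the sets $V$ coming from distinct prongs in $\mathcal B'$ are disjoint. Otherwise, a vertical segment of length less than $\delta$ joins the interiors of the two segments $\hat I$. Its length is positive, since the prongs are distinct. Slide it to the left until it first meets $\Sigma$. If one of its ends is still interior to its segment $\hat I$, this contradicts thickness. If not, we have found a vertical saddle connection. This proves the claim.

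So the number of prongs of a surface which belong to $\mathcal B'$ is at most $\frac1{2L\delta}\sum_C|C|$, summed over cylinders of circumference at most $3L$. By \eqref{eq:SV}, we get $\Prob(\mathcal B')\le9\pi L^2\carea(\sC)/(2L\delta n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prongs}]
Since $\nu$ is rotation invariant, we may assume that the prong points to the right. We represent it in $\sF_L$, so that $I\subset\hat I$. Statement (1) follows from Lemma \ref{lem:raise}. If the event in (2) occurs, then $h_i\le L$ for some $i$. By the two lemmas and the boundedness of $\carea$, its probability is at most $8\delta L+o(1)$ as $g\to\infty$. This holds for every $\delta>0$.
\end{proof}

\section{The exponents of strata}\label{sect:strata}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
Fix $\theta>\frac12$. Since $n\le4g$, it suffices to prove that
\begin{equation}\label{eq:goal}
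\frac1n\sum_i(\lambda_i-\theta)^+\to0
\end{equation}
along every sequence of non-hyperelliptic components with $g\to\infty$.

Fix $\eta,\delta,t>0$ and $M\geq3$. We will apply Proposition \ref{prop:averaging} to $\nu$, with $K=\lceil\eta n\rceil$ points. Almost surely, the segments of $J_0$ lie on non-singular horizontal leaves, and no endpoint of $J_0$ or $J_t$ lies on a vertical prong. Below, $o(1)$ refers to $g\to\infty$ with $\eta,\delta,t,M$ fixed. We will discard a few rectangles, and bound the Hilbert--Schmidt norm of what remains of $P_t$.

For $u\in\{0,t\}$, call an upward or downward prong {\em $u$-good} if its open initial segment $I$ of length $Me^u$ meets $J_u$, and no horizontal segment of positive length at most $3$ joins $I$ to itself. By Proposition \ref{prop:prongs}, the second condition fails with probability $o(1)$. When it holds, flowing $I$ to the left for time $e^{-u}$ sweeps out area $M$. The first condition holds if any of the $K$ points falls in this region. Since $|X|/n\to1$ in probability, a uniformly chosen prong fails to be $u$-good with probability at most $e^{-\eta M}+o(1)$.

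First, discard the $J_0$-rectangles of width less than $\delta$. With at most $6K$ exceptions, both endpoints of the base of a $J_0$-rectangle are points where downward prongs first meet $J_0$. Such a rectangle has a singularity on each vertical side. If its width is less than $\delta$, a horizontal segment of length less than $\delta$ joins the lower singularity to the downward prong of the higher one. So this prong either fails to be $0$-good, or satisfies the event in Proposition \ref{prop:prongs}(1) with $L=M$. Each prong is charged in this way by at most two rectangles. The expected number of discarded $J_0$-rectangles is therefore at most
\begin{equation}\label{eq:columns}
6K+2n\big(e^{-\eta M}+8\delta M+o(1)\big).
\end{equation}

Next, consider the $J_t$-rectangles. With at most $3K$ exceptions, the left side of such a rectangle consists of a downward prong and an upward prong from one singularity, each followed until it first meets $J_t$. Discard the exceptions, and also the rectangles for which one of these two prongs is not $t$-good. The expected number discarded is at most
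\begin{equation}\label{eq:rows}
3K+2n\big(e^{-\eta M}+o(1)\big).
\end{equation}

Let $R'$ be a remaining $J_t$-rectangle. We claim that a vertical segment crossing $R'$ meets each component of $J_0$ at most twice. Otherwise, two of the meetings are both below, or both above, the height of the singularity on the left side. Moving from them horizontally to that side gives two distinct points of one prong. These points lie on a common horizontal leaf, within distance $1+2w(R')\le3$ of each other. This is impossible for a $t$-good prong.

By the claim, $|R\cap R'|\le2w(R')h(R)$ for every $J_0$-rectangle $R$. If $R$ was not discarded, this gives $|R\cap R'|/|R|\le2w(R')/\delta$.

In the orthonormal bases of normalized indicator functions, $P_t$ has matrix entries $|R\cap R'|/(|R||R'|)^{1/2}$. Delete the rows and columns of the discarded rectangles. The squared Hilbert--Schmidt norm of the remaining matrix is
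$$\sum_{R'}\sum_R\frac{|R\cap R'|}{|R|}\cdot\frac{|R\cap R'|}{|R'|}\le\sum_{R'}\frac{2w(R')}{\delta}\le\frac{2Ke^{-t}}{\delta}.$$
So this matrix has at most $2Ke^{(1-2\theta)t}/\delta$ singular values exceeding $e^{(\theta-1)t}$. Restoring a row or a column is a change of rank at most one, and raises this count by at most one. By Proposition \ref{prop:averaging}, together with \eqref{eq:columns} and \eqref{eq:rows},
$$\limsup_{g\to\infty}\frac1n\sum_i(\lambda_i-\theta)^+\le9\eta+4e^{-\eta M}+16\delta M+\frac{2\eta}{\delta}\,e^{(1-2\theta)t}.$$
Let $t\to\infty$, then $\delta\to0$, then $M\to\infty$, and finally $\eta\to0$. Since $\theta>\frac12$, this proves \eqref{eq:goal}.
\end{proof}

\end{document}
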